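\documentclass[11pt]{amsart}
\usepackage{amssymb, latexsym}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Rmk}[equation]{Remark}

\newcommand{\x}{\mathbf x}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\rH}{\mathrm H}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Dre}{D_{\mathrm{re}}}
\newcommand{\Pre}{\Phi_+^{\mathrm{re}}}
\newcommand{\mult}{\mathrm{mult}}

\begin{document}

\title[Poles of Weyl Group Multiple Dirichlet Series]
{Poles of Weyl Group Multiple Dirichlet Series \\ for Simply-Laced Kac-Moody Root Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

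\begin{abstract}
Diaconu and Twiss conjectured that the multiple Dirichlet series governing the moments of quadratic $L$-functions over $\F_q(T)$ continue to the Tits cone of a Kac-Moody root system, with poles only along real roots. For every simply-laced Kac-Moody root system, we continue the quadratic series to the region $\mathfrak{Re}(s_i)>1/2+O(1/\log q)$ and prove that its poles there are simple and come from real roots. In particular, imaginary roots give no poles. For large fixed $q$, every moment then has an asymptotic expansion indexed by real roots, with error $O(X^{1/2+\varepsilon})$, where $X$ is the size of the family.
\end{abstract}

\maketitle

\section*{Introduction}

Diaconu, Goldfeld and Hoffstein \cite{DGH} proposed to obtain the $k$-th moment of quadratic Dirichlet $L$-functions from the poles of a Dirichlet series in $k+1$ variables. The functional equations of this series generate the Weyl group of a star-shaped diagram, which is of finite type for $k\le 3$, affine for $k=4$ and indefinite for $k\ge5$. Such series were attached to all finite root systems in \cite{BBCFH, CG}, and to symmetrizable Kac-Moody root systems by Lee and Zhang \cite{LZ}. Over $\F_q(T)$ there is a second, axiomatic construction, due to Diaconu and Pa\c{s}ol \cite{DP}, Whitehead \cite{Wh} and Sawin \cite{Sa}.

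For an infinite root system one would like to know how far the series continues and where its poles are. The natural denominator, written down in \cite{LZ}, has a factor for each positive root, real or imaginary. Diaconu and Twiss \cite{DT} conjectured for star-shaped diagrams that the series continues to the interior of the Tits cone and that only the real roots give poles. Their predictions for the secondary terms of the moments rest on both assertions.

In affine type, continuation over $\F_q(T)$ was obtained in \cite{BD, Wh, DPP}. In indefinite type, the regions found by Lee and Zhang, and recently by Popa and Walsh \cite{PW} over function fields, end before the first hyperplane attached to an imaginary root. By a different route, Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams \cite{MPPR} established, for large $q$, the main term of every moment predicted in \cite{CFKRS}. Their error term is larger than all the conjectured secondary terms.

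In this paper we treat quadratic characters and an arbitrary simply-laced root system of rank $r$. Put $x_i=q^{1/2-s_i}$, so that the fundamental chamber is $\mathfrak{Re}(s_i)\ge 1/2$. We prove that
\[ Z(\x)\prod_{\alpha\in\Pre}(1-q\,\x^{2\alpha}) \]
is holomorphic for $\mathfrak{Re}(s_i)>1/2+\log_q (128r)$, where the product is over the positive \emph{real} roots. Here $Z$ may be the series of Lee and Zhang over $\F_q(T)$, the axiomatic series, or the generating series of the moments over square-free discriminants (Theorems \ref{thm-axiom} and \ref{thm-main}, Proposition \ref{prop-LZ}). For the moments, this proves the Diaconu-Twiss description of the poles up to a distance $O_k(1/\log q)$ from the conjectured boundary (Theorem \ref{thm-moments}). We do not reach the boundary itself for fixed $q$ in indefinite type.

The coefficients of the axiomatic series are traces of Frobenius on the cohomology of a Nichols algebra, by work of Kapranov and Schechtman \cite{KS} and of Sawin and Whitehead \cite{SW}. Related shuffle algebras are used to bound arithmetic sums in \cite{ETW, Ma}. Poles come from non-nilpotent cohomology classes, and the difficulty is to exclude such classes in imaginary directions. Modulo $2$ the cohomology is a polynomial ring in which real and imaginary roots look alike. We show that they are distinguished modulo $4$: the Bockstein operator defines a system of quadrics, and a descent through the Weyl group shows that a root vector on all these quadrics is real. The classes of the real roots are then removed by a Koszul complex, in the spirit of Ginzburg and Kumar \cite{GK}. To make Frobenius act on this complex we use Lusztig's divided powers \cite{Lu}, whose sheaf-theoretic form was studied in finite type by Gaitsgory \cite{Ga}.

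There are five sections. Section 1 introduces the series and the Nichols algebra. In Section 2 we characterize the real roots by the Bockstein operator, and in Section 3 we deduce a bound for the cohomology of the Koszul complex. Section 4 constructs the action of Frobenius. In the last section we prove the main theorems and apply them to moments.

\section{Preliminaries}

Our reference for root systems is \cite{Kac}. Let $\Gamma$ be a graph on $I=\{1,\dots,r\}$ without loops or multiple edges. Let $Q=\bigoplus\Z\alpha_i$ be its root lattice, with positive cone $Q_+$ and height function $d$. Thus $(\alpha_i,\alpha_i)=2$, and for $i\ne j$ the number $(\alpha_i,\alpha_j)$ is $-1$ or $0$ according as $i,j$ are adjacent or not. We write $W$ for the Weyl group, $\sigma_i$ for the simple reflections, and $\Phi_+\supseteq\Pre$ for the positive roots and the positive real roots.

Fix a prime power $q\equiv1 \pmod 4$. For $\beta=\sum k_i\alpha_i$ put $\x^\beta=\prod x_i^{k_i}$. The product
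\[ \Dre(\x)=\prod_{\alpha\in\Pre}(1-q\,\x^{2\alpha}) \]
is holomorphic on the unit polydisc.

A \emph{coefficient system} is a family of complex numbers $p_e(\beta)$, for $e\ge1$ and $\beta\in Q_+$, with $p_e(0)=1$. Given a tuple $\mathbf f=(f_i)$ of monic polynomials in $\F_q[T]$ and a monic prime $\varpi$, put $\beta_\varpi=\sum \mathrm{ord}_\varpi(f_i)\alpha_i$. We define
\begin{equation}\label{eqn-Z}
H(\mathbf f)=\prod_\varpi p_{\deg\varpi}(\beta_\varpi)\prod_{\{\varpi,\varpi'\}}\left(\frac{\varpi}{\varpi'}\right)^{(\beta_\varpi,\beta_{\varpi'})},\qquad Z(\x)=\sum_{\mathbf f}H(\mathbf f)\prod_i x_i^{\deg f_i}.
\end{equation}
The second product is over unordered pairs of distinct primes, and the symbol is the quadratic one. We think of $x_i$ as $q^{1/2-s_i}$, so the factor $|f_1\cdots f_r|^{-1/2}$ is part of $H$.

\begin{Def}
Let $M\ge r$. A coefficient system is \emph{$M$-admissible} if $p_e(\alpha_i)=q^{-e/2}$ for all $i$ and $e$, and if for $d(\beta)\ge2$ the function $e\mapsto p_e(\beta)$ is a sum of $n(\beta)$ functions $\pm\omega^e$ with $|\omega|\le q^{-1}$, where $\sum_{d(\beta)=m}n(\beta)\le M^m$ for every $m\ge2$.
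\end{Def}

To pass between coefficient systems we will adjoin auxiliary vertices. An \emph{extension} of $\Gamma$ is a finite graph $J$, without loops or multiple edges and containing $\Gamma$ as a full subgraph, together with labels $\epsilon_j\in\{0,1\}$ that vanish on $I$. Denote its root lattice by $Q^J\supseteq Q$. Let $Z_J$ be Sawin's axiomatic series \cite{Sa} for the quadratic character and the adjacency matrix of $J$ with diagonal entries $\epsilon_j$, with each variable scaled by $q^{-1/2}$. The series $Z_I$ is the axiomatic series of $\Gamma$.

We recall its construction. Fix a prime $\ell\nmid q$ and identify $K=\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $X_n$ be the affine space of monic polynomials of degree $n$, let $X=\bigsqcup X_n$, and let $u$ be the inclusion of the square-free locus. For $\beta=\sum k_j\alpha_j\in Q^J_+$ of height $n$, consider the tuples $(f_j)$ of degrees $k_j$ with square-free product, and on them the quadratic Kummer sheaf of
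\[ \prod_j\mathrm{Res}(f_j',f_j)^{\epsilon_j}\prod_{\text{edges }\{j,k\}}\mathrm{Res}(f_j,f_k). \]
Push it forward along $(f_j)\mapsto\prod f_j$, apply $[n](n/2)$, and call the result $\mathcal L_\beta$. We obtain $Q^J$-graded perverse sheaves $\mathcal B=\bigoplus u_{!*}\mathcal L_\beta$ and $\mathcal S=\bigoplus Ru_*\mathcal L_\beta$ on $X$, with $\mathcal B\subseteq\mathcal S$. By the trace formula,
\begin{equation}\label{eqn-trace}
Z_J(-\x)=\sum_{m,\beta}(-1)^m\,\mathrm{Tr}\big(\Fr,\rH^m_c(X_{\overline{\F}_q},\mathcal B_\beta)\big)\,\x^\beta .
\end{equation}
The eigenvalues on $\rH_c^m$ have absolute value at most $q^{m/2}$ by \cite{De}. Sawin's axioms give the following.

\begin{Thm}[{\cite[Theorem 1.1]{Sa}}]\label{thm-sawin}
The series $Z_J$ has the form \eqref{eqn-Z} for the graph $J$, with $p_e(\alpha_j)=(-1)^{(e-1)\epsilon_j}q^{-e/2}$. For $d(\beta)\ge2$, the function $p_e(\beta)$ is a sum of at most $\dim\rH^*_c(X_{\overline{\F}_q},\mathcal B_\beta)$ functions $\pm\omega^e$ with $|\omega|\le q^{-1}$.
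\end{Thm}

Order $J$ and define a bicharacter $\chi:Q^J\times Q^J\to\{\pm1\}$ by letting $\chi(\alpha_j,\alpha_k)=-1$ exactly when $j<k$ are adjacent, or $j=k$ and $\epsilon_j=0$. For $\alpha,\beta\in Q$ we have
\[ \chi(\alpha,\beta)\chi(\beta,\alpha)=(-1)^{(\alpha,\beta)},\qquad \chi(\alpha,\alpha)=(-1)^{(\alpha,\alpha)/2}. \]
The \emph{shuffle algebra} $\Sh$ is the free $\Z$-module on the words $(j_1\cdots j_n)$ in $J$, graded by $Q^J$. Its coproduct $\Delta$ is deconcatenation. Its product is the sum over shuffles, with a factor $\chi(\alpha_j,\alpha_k)$ whenever a letter $j$ of the first word ends up after a letter $k$ of the second. It is a bialgebra for the rule $(a\otimes b)(a'\otimes b')=\chi(\deg b,\deg a')\,aa'\otimes bb'$. Let $B\subseteq\Sh$ be the subring generated by the letters $\theta_j=(j)$. Then $B_K=B\otimes K$ is the \emph{Nichols algebra}. The part of $B$ with degrees in $Q$ does not depend on $J$.

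For a connected graded coalgebra $C$, write $C_+$ for the part of positive degree and $\bar\Delta$ for the reduced coproduct. We denote by $\Omega(C)=\bigoplus_m C_+^{\otimes m}$ the cobar complex, a differential graded algebra under concatenation, and by $\rH^*(C)$ its cohomology.

\section{Real Roots and the Bockstein Operator}

In this section we reduce $B$ modulo $2$ and show that the Bockstein operator on its cohomology detects the real roots.

\medskip

Since $\chi\equiv1\pmod 2$, the ring $B/2$ is an ordinary Hopf algebra over $\F_2$, generated by the primitive images $e_j$ of the $\theta_j$. By \cite[\S6]{MM} it is the restricted enveloping algebra of the restricted Lie algebra $\fa=\bigoplus\fa_\beta$ generated by the $e_j$. This Lie algebra is spanned by Lie monomials in the $e_j$ and their iterated squares. In particular, $\fa_\beta$ is spanned by Lie monomials if $\beta\notin2Q^J$. By the Poincar\'e-Birkhoff-Witt theorem, the coalgebra $B/2$ is the tensor product of the coalgebras $\F_2\oplus\F_2a$, where $a$ runs over a basis of $\fa$. Hence
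\[ P:=\rH^*(B/2)=\mathrm{Sym}(\fa), \]
with $\fa$ in cohomological degree one. We write $a^{[2]}$ for the square in $\fa$ and $a^2$ for the square in $P$, and we extend each $\ad_a$ to a derivation of $P$. The Bockstein operator $\partial$ of $\Omega(B)$ is a derivation of $P$ with $\partial^2=0$.

In the rest of this section we take $J=I$.

\begin{Lem}\label{lem-bock}
For $a\in\fa_\alpha$ and $b\in\fa_\beta$ we have
\begin{align*}
\partial[a,b]&=\ad_a\partial b+\ad_b\partial a+(\alpha,\beta)\,ab,\\
\partial a^{[2]}&=\ad_a\partial a+\big(1+\tfrac12(\alpha,\alpha)\big)\,a^2 .
\end{align*}
\end{Lem}

\begin{proof}
Choose lifts $\tilde a,\tilde b\in B$ and write $\bar\Delta\tilde a=2c_a$ and $\bar\Delta\tilde b=2c_b$. Then $\partial a$ is the class of $c_a$. Put $\hat a=\tilde a\otimes1+1\otimes\tilde a$, and define $\hat b$ likewise. Modulo $4$,
\begin{align*}
\bar\Delta[\tilde a,\tilde b]&\equiv2[\hat a,c_b]+2[c_a,\hat b]+(1-\chi(\beta,\alpha))\,\tilde a\otimes\tilde b+(\chi(\alpha,\beta)-1)\,\tilde b\otimes\tilde a,\\
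\bar\Delta(\tilde a^2)&\equiv2[\hat a,c_a]+(1+\chi(\alpha,\alpha))\,\tilde a\otimes\tilde a .
\end{align*}
Divide by $2$ and take classes.
\end{proof}

For $i\in I$ let $\fa^i=\bigoplus_{\beta\ne\alpha_i}\fa_\beta$. We have $\theta_i^2=0$, and $\theta_i$ commutes with $\theta_j$ unless $j$ is adjacent to $i$. So $\fa^i$ is the restricted subalgebra generated by the $e_j$ with $j\neq i$ and the $[e_i,e_j]$ with $j$ adjacent to $i$.

\begin{Lem}\label{lem-refl}
There is an involution $\varphi_i$ of the restricted Lie algebra $\fa^i$ which exchanges $e_j$ and $[e_i,e_j]$ for $j$ adjacent to $i$ and fixes the other $e_j$. It maps $\fa_\beta$ onto $\fa_{\sigma_i\beta}$. Consequently $\dim\fa_\alpha=1$ for $\alpha\in\Pre$.
\end{Lem}

\begin{proof}
We reduce Lusztig's symmetry modulo $2$. Let $v=\sqrt{-1}$. The bicharacters $\chi(\alpha,\beta)$ and $v^{(\alpha,\beta)}$ agree for $\alpha=\beta$. So twisting the product of $B\otimes\Z[v]$ by a suitable bicharacter with values in the powers of $v$ gives the ring $B'$ defined as the free $\Z[v]$-algebra on the $\theta_j$ modulo the radical of Lusztig's form \cite[1.2.3]{Lu}. The twist is trivial modulo $1+v$, and thus $B'/(1+v)=B/2$.

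For $j$ adjacent to $i$, put $\theta_j^+=\theta_j\theta_i-v^{-1}\theta_i\theta_j$ and $\theta_j^-=\theta_i\theta_j-v^{-1}\theta_j\theta_i$. Let $A^\pm\subseteq B'$ be the subalgebra generated by the $\theta_j^\pm$ and all the $\theta_j$ with $j\ne i$. The Serre relations and $\theta_i^2=0$ give
\[ B'=A^++\theta_iA^+=A^-+A^-\theta_i . \]
By \cite[38.1.6]{Lu}, both sums are orthogonal. Hence they are direct, and the form is nondegenerate on $A^\pm$. By \cite[38.1.3, 38.2.1]{Lu}, the substitution $\theta_j\mapsto\theta_j^+$, $\theta_j^-\mapsto\theta_j$ for $j$ adjacent to $i$, with the other $\theta_j$ fixed, preserves the form on polynomials in these generators. (The cited identities are over $\Z[v^{\pm1},(1-v^{-2})^{-1}]$ with $v$ an indeterminate, so they specialize.) The substitution therefore defines an isomorphism $A^-\to A^+$. Being direct summands of $B'$, both $A^+$ and $A^-$ reduce modulo $1+v$ to the restricted enveloping algebra of $\fa^i$. This gives $\varphi_i$.
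\end{proof}

A linear map $\xi:\fa_\alpha\to\overline{\F}_2$, extended by zero to $\fa$, is a point at which elements of $P$ can be evaluated. The next proposition is the main step of the paper. The quadrics $\partial a$ play the role of the equations of the restricted nullcone in \cite{FP}.

\begin{Prop}\label{prop-key}
Let $\xi:\fa_\alpha\to\overline{\F}_2$ be a nonzero linear map such that $(\partial a)(\xi)=0$ for all $a\in\fa$. Then $\alpha$ is a real root.
\end{Prop}

\begin{proof}
We first compare $\partial$ with $\varphi_i$. For $a\in\fa^i$ put $Ea=[e_i,a]$ and write
\[ \partial a=\partial_ia+e_i\,Fa,\qquad \partial_ia\in\mathrm{Sym}^2(\fa^i),\quad Fa\in\fa^i . \]
There is no term $e_i^2$ because $\fa_{2\alpha_i}=0$. Substitute this into Lemma \ref{lem-bock}. The terms divisible by $e_i$ show that $F$, like $E$, is a derivation of the restricted Lie algebra $\fa^i$. The other terms give, for $a,b\in\fa^i$ of degrees $\beta,\gamma$,
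\begin{align}
\partial_i[a,b]&=\ad_a\partial_ib+\ad_b\partial_ia+(\beta,\gamma)\,ab+Ea\cdot Fb+Fa\cdot Eb,\label{eqn-di}\\
\partial_ia^{[2]}&=\ad_a\partial_ia+\big(1+\tfrac12(\beta,\beta)\big)a^2+Ea\cdot Fa.\nonumber
\end{align}
We have $\partial e_j=0$, and $\partial[e_i,e_j]=e_ie_j$ for $j$ adjacent to $i$. So $\partial_i$ vanishes on the generators of $\fa^i$, and $\varphi_iE=F\varphi_i$ holds on the generators and hence everywhere. The two formulas above are symmetric in $E$ and $F$, and their coefficients are $W$-invariant. It follows that $\varphi_i$ commutes with $\partial_i$.

Let $\nu(\xi)$ be the number of $\gamma\in Q_+$ with $\xi([\fa_\gamma,\fa_{\alpha-\gamma}])\ne0$. We use induction on $\nu(\xi)$, and we may assume that $\alpha$ is not simple. Choose $a\in\fa_\alpha$ with $\xi(a)\ne0$. Each monomial of $\ad_a\partial a$ has a factor of height greater than $d(\alpha)$, so it vanishes at $\xi$. The second formula of Lemma \ref{lem-bock} then shows that $\frac12(\alpha,\alpha)$ is odd. Thus $\alpha\notin2Q$, and $\fa_\alpha$ is spanned by Lie monomials. We can therefore find $i$ and $b\in\fa_{\alpha-\alpha_i}\subseteq\fa^i$ with $\xi(Eb)\ne0$.

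Now let $a\in\fa_{\alpha+\alpha_i}$, and evaluate \eqref{eqn-di} at $\xi$. The left side vanishes, since $\xi(e_i)=0$. The terms $\ad_a\partial_ib$, $ab$ and $Ea\cdot Fb$ vanish for reasons of height. A monomial $a'[b,a'']$ of $\ad_b\partial_ia$ can be nonzero at $\xi$ only if $a''\in\fa^i$ has degree $\alpha_i$, which is impossible. We are left with $\xi(Fa)\,\xi(Eb)=0$. Hence $\xi\circ F=0$.

The map $\xi'=\xi\circ\varphi_i$ on $\fa_{\sigma_i\alpha}$ satisfies the hypothesis of the proposition, because $\varphi_i$ commutes with $\partial_i$. Among the decompositions counted by $\nu(\xi)$ and $\nu(\xi')$, those in which neither part is $\alpha_i$ correspond under $\sigma_i$. The degree $\gamma=\alpha_i$ is counted by $\nu(\xi)$. It is not counted by $\nu(\xi')$, since $\xi'\circ E=\xi\circ F\circ\varphi_i=0$. So $\nu(\xi')<\nu(\xi)$, and $\sigma_i\alpha$ is real by induction.
\end{proof}

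For $\alpha\in\Pre$, let $e_\alpha$ be the nonzero element of $\fa_\alpha$.

\begin{Lem}\label{lem-null}
Every element of $\fa$ is nilpotent modulo the ideal of $P$ generated by $\partial\fa$ and the $e_\alpha$, $\alpha\in\Pre$.
\end{Lem}

\begin{proof}
Assume this for heights less than $h$. Modulo the variables of height less than $h$, the elements $\partial a$ with $a$ of height $2h$ are quadratic forms in the finitely many variables of height $h$. Together with the $e_\alpha$ of height $h$, they define a closed cone over $\overline{\F}_2$. This cone is stable under the torus that defines the $Q$-grading. If it were nonzero, it would contain a nonzero weight vector by Borel's fixed point theorem. By Proposition \ref{prop-key} its weight would be a real root $\alpha$, contradicting the equation $e_\alpha=0$. Now apply the Nullstellensatz.
\end{proof}

\section{The Koszul Complex of the Real Roots}

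In this section we enlarge $B$ to a coalgebra $C$ whose cobar complex is a Koszul complex on one class for each positive real root, and we bound its cohomology. The extension $J$ is again arbitrary.

\medskip

For $i\in I$ let $y_i$ be the word $(ii)\in\Sh$. A real root is not in $2Q$, so we can write each $e_\alpha$ as a Lie monomial in the $e_i$. Let $y_\alpha\in\Sh_{2\alpha}$ be the same Lie monomial in the $y_i$. Note that $\chi$ is trivial when one argument lies in $2Q$.

\begin{Lem}\label{lem-y}
We have $[y_\alpha,B]\subseteq B_+$ and $c_\alpha:=\bar\Delta y_\alpha\in B\otimes B$. The class of the cocycle $c_\alpha$ in $P$ is $e_\alpha^2$.
\end{Lem}

\begin{proof}
Expanding the shuffles gives
\[ [y_i,\theta_j]=\big(\chi(\alpha_i,\alpha_j)-\chi(\alpha_j,\alpha_i)\big)(iji)=\chi(\alpha_i,\alpha_j)\,\theta_i\theta_j\theta_i,\qquad\bar\Delta y_i=\theta_i\otimes\theta_i . \]
Let $y,y'$ be Lie monomials in the $y_i$, with reduced coproducts $c,c'$. Then
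\[ \bar\Delta[y,y']=[c,c']+[y\otimes1+1\otimes y,c']-[y'\otimes1+1\otimes y',c], \]
and the first two assertions follow by induction.

In the ring of symmetric tensors in $B/2\otimes B/2$, the tensors $a\otimes b+b\otimes a$ span an ideal $\mathfrak N$, and $a\mapsto a\otimes a$ is a ring homomorphism modulo $\mathfrak N$. Suppose that $c\equiv e\otimes e$ and $c'\equiv e'\otimes e'$ modulo $2$ and $\mathfrak N$. Then the last two terms above lie in $\mathfrak N$, and $[c,c']\equiv[e,e']\otimes[e,e']$. By induction, $c_\alpha\equiv e_\alpha\otimes e_\alpha$.

Finally, extend any linear map $\xi:\fa\to\overline{\F}_2$ to $B/2$, with $\xi(1)=0$. Its square in the dual algebra is zero, by the description of the coalgebra $B/2$. So the value at $\xi$ of the class of a $2$-cocycle $c$ is $(\xi\otimes\xi)(c)$. As $\xi\otimes\xi$ kills $\mathfrak N$, the class of $c_\alpha$ takes the value $\xi(e_\alpha)^2$ for every $\xi$.
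\end{proof}

Adjoin to $\Sh$ central primitive variables $t_\alpha$ of degree $2\alpha$, for $\alpha\in\Pre$. Fix a total order on $\Pre$. For a finitely supported family $\mathbf k=(k_\alpha)$ of nonnegative integers, let $Y^{\mathbf k}$ be the ordered product $\prod(y_\alpha+t_\alpha)^{k_\alpha}$. We define
\[ C=\bigoplus_{\mathbf k}B\,Y^{\mathbf k}\subseteq\Sh[\mathbf t]. \]
Expand $\Delta(bY^{\mathbf k})$, and move the factors from $B$ to the left by Lemma \ref{lem-y}. The result is a sum of terms $b'Y^{\mathbf k'}\otimes b''Y^{\mathbf k''}$ with $\mathbf k'+\mathbf k''\le\mathbf k$. Thus $C$ is a coalgebra. It is filtered by $\sum k_\alpha$, with associated graded coalgebra $B\otimes\Z[\mathbf t]$.

Put $\bar P=P/(e_\alpha^2:\alpha\in\Pre)$. The derivation $\partial$ descends to $\bar P$.

\begin{Lem}\label{lem-koszul}
For all $m$ and $\beta$, we have $\dim_K\rH^m(C_K)_\beta\le\dim_{\F_2}\rH^m(\bar P,\partial)_\beta$.
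\end{Lem}

\begin{proof}
Let $\Omega'\subseteq\Omega(C)$ be the subcomplex spanned by the tensors $b_1Y^{\mathbf k_1}\otimes\dots\otimes b_mY^{\mathbf k_m}$ for which every entry of $\mathbf k_1+\dots+\mathbf k_m$ is at most $1$. Over any field, the filtration of $\Omega(C)$ gives a multiplicative spectral sequence with $E_1=\rH^*(B)\otimes\rH^*(\Z[\mathbf t])$, cohomology being taken over that field. The $E_1$-page for $\Omega'$ is the part of degree at most $1$ in each $t_\alpha$. It is free over $\rH^*(B)$ on the square-free monomials in the classes $\eta_\alpha$ of the $t_\alpha$. In characteristic zero this is all of $E_1$, so $\Omega'\otimes K$ computes $\rH^*(C_K)$.

Over $\F_2$ we have $d_1\eta_\alpha=e_\alpha^2$ by Lemma \ref{lem-y}. So the $E_1$-page for $\Omega'/2$ is the Koszul complex of the regular sequence $(e_\alpha^2)$ in $P$. Hence $\rH^*(\Omega'/2)=\bar P$, and the inclusion $\Omega(B)\subseteq\Omega'$ induces the quotient map. By naturality, the Bockstein operator of $\Omega'$ is $\partial$. Each $\Omega'_\beta$ is a finite complex of finitely generated free abelian groups, so its Betti numbers are bounded by the dimensions of its Bockstein cohomology.
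\end{proof}

\begin{Prop}\label{prop-bound}
Let $\x=(x_j)_{j\in J}$ be positive real numbers such that
\begin{equation}\label{eqn-hyp}
\sum_{\beta\in Q}(\dim\fa_\beta)\,\x^\beta<\infty\qquad\text{and}\qquad q^{1/2}\sum_{\beta\notin Q}(\dim\fa_\beta)\,\x^\beta\le\frac12 .
\end{equation}
Then $\sum_{m,\beta}\dim\rH^m(C_K)_\beta\;q^{m/2}\x^\beta$ is bounded by a constant depending only on $\Gamma$, $q$ and $(x_i)_{i\in I}$.
\end{Prop}

\begin{proof}
Choose a homogeneous basis of $\fa$, and give a basis element $a$ of degree $\beta$ the weight $w(a)=q^{1/2}\x^\beta$. Let $\Sigma$ be the set of basis elements, other than the $e_\alpha$, with $w(a)>1/2$. By \eqref{eqn-hyp} it is finite and its elements have degrees in $Q$. By Lemma \ref{lem-null} there is an $N$, independent of $J$, such that each $a\in\Sigma$ satisfies an equation $a^N=\sum g_\alpha e_\alpha+\sum g_b\,\partial b$ in $P$. Squaring it, we find
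\[ a^{2N}=\partial\Big(\sum g_b^2\,b\,\partial b\Big)\qquad\text{in }\bar P. \]
The $a^{2N}$ form a regular sequence in $\bar P$, and each acts as zero on the cohomology of every successive quotient. By the long exact sequences, $\rH^*(\bar P,\partial)$ embeds in the cohomology of $\bar P/(a^{2N}:a\in\Sigma)$. By Lemma \ref{lem-koszul}, our sum is at most the weighted Hilbert series of this last ring, which is
\[ \prod_{\alpha\in\Pre}\big(1+w(e_\alpha)\big)\ \prod_{a\in\Sigma}\ \sum_{k<2N}w(a)^k\ \prod_{\text{other }a}\big(1-w(a)\big)^{-1}. \]
The factors with degrees in $Q$ give a convergent product independent of $J$. The remaining factors contribute at most $2$.
\end{proof}

\section{The Action of Frobenius}

In this section we express $\Dre Z_J$ as a trace on $\rH^*(C_K)$. The coalgebra $C$ is in general not a bialgebra, so it has no perverse sheaf of its own. We build it from two bialgebras that do. All algebras in this section are over $K$, and we drop the subscript.

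\medskip

Let $U\subseteq\Sh$ be the subalgebra generated by $B$ and the $y_i$, $i\in I$. It is the smallest sub-bialgebra that agrees with $\Sh$ in the degrees $\alpha_j$ ($j\in J$) and $2\alpha_i$ ($i\in I$). By Lemma \ref{lem-y} we have $B_+U=UB_+$. So $G=U/B_+U$ is the largest quotient bialgebra of $U$ that vanishes in height one. It is generated by the primitive images $\bar y_i$ of the $y_i$, and hence is the enveloping algebra of a graded Lie algebra $\mathfrak l$. The coaction $\rho:U\to U\otimes G$ induced by $\Delta$ satisfies
\[ \rho(\theta_j)=\theta_j\otimes1,\qquad\rho(y_i)=y_i\otimes1+1\otimes\bar y_i . \]
One sees on these generators that $\rho$ is a map of bialgebras. As for any connected Hopf algebra, $U$ is a free $B$-module and a cofree $G$-comodule; the proofs in \cite[\S4]{MM} are unaffected by the signs $\chi$. Comparing Hilbert series shows that its space of coinvariants is $B$.

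Sending $\mathbf t^{\mathbf k}$ to the ordered product $\prod\bar y_\alpha^{k_\alpha}$ defines a map of coalgebras $K[\mathbf t]\to G$. The cotensor product of $U$ and $K[\mathbf t]$ over $G$ contains $C$, since both coactions send $bY^{\mathbf k}$ to $b\prod(y_\alpha+\bar y_\alpha+t_\alpha)^{k_\alpha}$. It has the same Hilbert series as $C$, so it equals $C$. Pass to graded duals. Then $G^*$ and $K[\mathbf t]^*$ are polynomial rings, $U^*$ is a $G^*$-algebra which is free as a module, and
\begin{equation}\label{eqn-basechange}
U^*\otimes_{G^*}K=B^*,\qquad U^*\otimes_{G^*}K[\mathbf t]^*=C^* .
\end{equation}

We next recall the dictionary between bialgebras and sheaves. Stratify $X$ by the multiplicities of the roots. Let $\iota:X_{\mathbb R}\to X(\mathbb C)$ be the inclusion of the polynomials with only real roots. It has an $m$-cell for each sequence $(n_1,\dots,n_m)$ of multiplicities. A coalgebra $A$, graded by height and connected, defines a sheaf $\mathsf R(A)$ on $X_{\mathbb R}$. Its stalk on this cell is $A_{n_1}\otimes\dots\otimes A_{n_m}$, and its generalization maps are given by the coproduct. The cellular complex computing $R\Gamma_c(X_{\mathbb R},\mathsf R(A))$ is $\Omega(A)$.

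\begin{Thm}[{\cite[\S3.3 and Chapter 4]{KS}}]\label{thm-KS}
Consider $Q^J$-graded vector spaces with the braiding $\chi$. There is an equivalence $L$ from connected graded bialgebras in this category to factorizable perverse sheaves on $X(\mathbb C)$ with values in it. The functor $\iota^!$ is exact on such sheaves, and $\iota^!L(A)=\mathsf R(A)$. The product of $A$ is recovered in the same way from the Verdier dual. The free algebra, the Nichols algebra and the shuffle algebra on a space of generators correspond to the extensions $u_!$, $u_{!*}$ and $Ru_*$ of the local system on which a half twist acts as minus the braiding.
\end{Thm}

In particular $L(B)=\mathcal B$ and $L(\Sh)=\mathcal S$. The natural map
\begin{equation}\label{eqn-cobar}
\Omega(A)=R\Gamma_c(X_{\mathbb R},\iota^!L(A))\longrightarrow R\Gamma_c(X(\mathbb C),L(A))
\end{equation}
is a quasi-isomorphism, because scaling the roots identifies both sides with the costalks at the points $T^n$.

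Multiplication $X\times X\to X$ is finite, so it defines a symmetric monoidal product $\star$ on perverse sheaves. A product of polynomials has real roots exactly when both factors do. By base change, $\iota^!$ therefore commutes with $\star$, and also with direct image along $g\mapsto g^2$. The same is true of Verdier duality. Hence $L(A\otimes G)=L(A)\star L(G)$, compatibly with the symmetry of $G\otimes G$. Likewise, for a bialgebra with trivial braiding, doubling the degrees corresponds to direct image along $g\mapsto g^2$.

These sheaves can be moved to characteristic $p$ in the usual way. Let $\mathcal O$ be the ring of Witt vectors of $\overline{\F}_q$, embedded in $\mathbb C$. On the space $\mathrm{Conf}_m$ of $m$ distinct ordered points of the line, consider the quadratic Kummer sheaves of products of differences $z_a-z_b$. Let $\mathcal D$ be the thick subcategory generated by their direct images with compact support along the maps $(z_a)\mapsto\prod(T-z_a)^{n_a}$. It is stable under $\star$, duality and perverse subquotients, and it contains each $\mathcal S_\beta$. Over $\mathcal O$, the space $\mathrm{Conf}_m$ has a smooth compactification with relative normal crossings boundary, and our sheaves are tame. So their direct images commute with base change \cite[Th.\ finitude, Appendice]{SGA}. As in \cite[\S6.1]{BBD}, restriction gives equivalences from $\mathcal D$ over $\mathcal O$ to $\mathcal D$ over $\overline{\F}_q$ and over $\mathbb C$. They respect perversity, strata, $\star$ and $R\Gamma_c$. We may thus regard $\mathcal U=L(U)$ and $\mathcal G=L(G)$ as sheaves over $\overline{\F}_q$.

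\begin{Lem}\label{lem-frob}
(1) The Frobenius structure of $\mathcal S$ induces Frobenius structures on $\mathcal U$ and $\mathcal G$. The coaction $\mathcal U\to\mathcal U\star\mathcal G$ and the coproduct $\mathcal G\to\mathcal G\star\mathcal G$ commute with Frobenius.

(2) Frobenius acts on $\rH^1_c(X_{\overline{\F}_q},\mathcal G)=\mathfrak l$ as multiplication by $q$.
\end{Lem}

\begin{proof}
(1) Whether a subsheaf or a morphism is compatible with factorization can be tested near the rational points $(T^n,(T-1)^{n'})$ of $X_n\times X_{n'}$. Multiplication is \'etale at such a point. The resultants between the two groups of roots take the values $\pm1$ there, so they have square roots on the henselization. This identifies the pullback of $\mathcal S$ with $\mathcal S\boxtimes\mathcal S$ near the point, over $\F_q$. The identification comes from isomorphisms of rank one local systems on the spaces of tuples, so in each bidegree it is a scalar multiple of the factorization isomorphism of Theorem \ref{thm-KS}. Thus the factorization isomorphisms commute with Frobenius, and Frobenius permutes the factorizable subsheaves of $\mathcal S$. The characterizations of $U$ as a smallest subobject and of $G$ as a largest quotient show that it preserves $\mathcal U$ and $\mathcal G$.

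For the same reason, the Frobenius conjugate of the coaction corresponds to a bialgebra map $U\to U\otimes G$. This map has the same projections to $U$ and to $G$ as $\rho$. A coalgebra map into a tensor product is determined by its two projections, so it equals $\rho$. The same argument applies to the coproduct of $G$.

(2) Let $\tilde G$ be the free algebra on primitive generators $\bar y_i$. The map $\tilde G\to G$ is bijective in height two and surjective on primitive elements. By Theorem \ref{thm-KS}, $L(\tilde G)$ is the extension by zero of the restriction of $\mathcal G$ to the squares of square-free polynomials. So it has a compatible Frobenius structure, and it suffices to treat $\rH^1_c(L(\tilde G))$.

The sheaf $\mathcal G_{2\alpha_i}=\mathcal S_{2\alpha_i}/\mathcal B_{2\alpha_i}$ is $K[1]$ on the line of squares, with trivial Frobenius. The pullback of $\mathcal G$ to $\mathrm{Conf}_m$ along $(z_a)\mapsto\prod(T-z_a)^2$ is geometrically constant. By factorization and induction on $m$, it is a sum of copies of $K[m]$ with trivial Frobenius. Hence $\rH^1_c(L(\tilde G))$ is a summand of a sum of spaces $\rH_c^{m+1}(\mathrm{Conf}_m,K)$. These are dual to $\rH^{m-1}(\mathrm{Conf}_m,K)(m)$, and the cohomology of $\mathrm{Conf}_m$ is generated by the Kummer classes of the $z_a-z_b$. So Frobenius acts on them by $q$.
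\end{proof}

For $\beta\in Q^J_+$, let $\kappa(\beta)$ be the largest number of distinct elements of $\Pre$ whose heights have sum at most $d(\beta)/2$.

\begin{Prop}\label{prop-frob}
The spaces $\rH^m(C)_\beta$ carry automorphisms $\Fr$, with eigenvalues of absolute value at most $q^{(m+\kappa(\beta))/2}$, such that
\[ \Dre(\x)\,Z_J(-\x)=\sum_{m,\beta}(-1)^m\,\mathrm{Tr}\big(\Fr,\rH^m(C)_\beta\big)\,\x^\beta . \]
\end{Prop}

\begin{proof}
We work in the derived $\infty$-category of $Q^J$-graded vector spaces. Tensor products are derived, and $R\Gamma_c$ is symmetric monoidal for $\star$ by the K\"unneth formula \cite{LiuZ}. For a connected coalgebra $A$ of finite type, let $\mathsf b(A^*)$ be the dual of $R\Gamma_c(X_{\mathbb R},\mathsf R(A))$. This is the bar complex of the algebra $A^*$. Since $\mathsf R(A\otimes A')=\mathsf R(A)\star\mathsf R(A')$, the functor $\mathsf b$ is symmetric monoidal. Thus $\mathsf b(G^*)$ is a commutative algebra and $\mathsf b(U^*)$ is a module over it. We claim that
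\begin{equation}\label{eqn-bar}
\mathsf b(U^*)\otimes_{\mathsf b(G^*)}K\simeq\mathsf b(B^*),\qquad\mathsf b(U^*)\otimes_{\mathsf b(G^*)}\mathsf b(K[\mathbf t]^*)\simeq\mathsf b(C^*).
\end{equation}
Indeed, let $S$ be $K$ or $K[\mathbf t]^*$. The left sides are obtained by applying $\mathsf b$ to the simplicial algebra $U^*\otimes(G^*)^{\otimes\bullet}\otimes S$ and taking the realization. By freeness, this simplicial algebra resolves $U^*\otimes_{G^*}S$. By the Eilenberg-Zilber theorem the same holds for the tensor powers of the augmentation ideals, and so for the bar complexes. Now use \eqref{eqn-basechange}.

The equivalence \eqref{eqn-cobar} is monoidal. So Lemma \ref{lem-frob}(1) gives an action of Frobenius on the commutative algebra $\mathsf b(G^*)$ and on its module $\mathsf b(U^*)$. The first equivalence in \eqref{eqn-bar} is equivariant, since it is induced by the inclusion of the trivial subcomodule $\mathcal B\subseteq\mathcal U$.

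For a graded space $V$, let $\Lambda(V)$ be the free commutative algebra on $V$ placed in homological degree one. The bar complex of a polynomial ring in one variable has homology $K$ in degrees $0$ and $1$ only. Hence $\mathsf b(G^*)\simeq\Lambda(\mathfrak l^*)$ and $\mathsf b(K[\mathbf t]^*)\simeq\Lambda(\mathfrak t^*)$, where $\mathfrak t$ is the span of the $t_\alpha$. The first of these equivalences can be chosen equivariant. To see this, note that a complex over the principal ideal domain $K[\Fr^{\pm1}]$ is equivalent to its homology. So there is an equivariant map $\mathfrak l^*[1]\to\mathsf b(G^*)$ inducing the identity on $\rH_1$, and it extends to the free algebra.

A map out of $\Lambda(\mathfrak l^*)$ is determined up to homotopy by its effect on $\rH_1$. So the map $\mathsf b(G^*)\to\mathsf b(K[\mathbf t]^*)$ is homotopic to the one induced by a linear map $\mathfrak l^*\to\mathfrak t^*$. Let Frobenius act on $\mathfrak t$ by $q$. By Lemma \ref{lem-frob}(2) this linear map is equivariant. We obtain an action of Frobenius on
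\[ \mathsf b(C^*)\simeq\mathsf b(U^*)\otimes_{\Lambda(\mathfrak l^*)}\Lambda(\mathfrak t^*). \]
Filter $\Lambda(\mathfrak t^*)$ by the powers of its augmentation ideal, use the first equivalence in \eqref{eqn-bar}, and dualize. This gives an equivariant spectral sequence, finite in each degree $\beta$, from
\[ \bigoplus_{i+k=m}\rH^i_c(X_{\overline{\F}_q},\mathcal B)\otimes{\bigwedge}^k\mathfrak t\qquad\text{to}\qquad\rH^m(C). \]
The trace identity follows from \eqref{eqn-trace}. The eigenvalues on the term $(i,k)$ have absolute value at most $q^{i/2+k}=q^{(m+k)/2}$, and this term vanishes in degree $\beta$ unless $k\le\kappa(\beta)$.
\end{proof}

\section{The Multiple Dirichlet Series}

In this section we prove the main theorems, first for the axiomatic series and then for all admissible coefficient systems. We then apply them to the series of Lee and Zhang and to moments.

\medskip

\begin{Lem}\label{lem-unif}
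Let $\x$ satisfy \eqref{eqn-hyp} and let $0<\eta<1$. The sum of the absolute values of the terms of the power series $\Dre Z_J$ at $\eta\x$ is bounded in terms of $\Gamma$, $q$, $\eta$ and $(x_i)_{i\in I}$.
\end{Lem}

\begin{proof}
There are finitely many roots of each height, so $\kappa(\beta)=o(d(\beta))$, uniformly in $J$. Thus $q^{\kappa(\beta)/2}\eta^{d(\beta)}$ is bounded. Combine Propositions \ref{prop-bound} and \ref{prop-frob}, noting that $\Dre(-\x)=\Dre(\x)$.
\end{proof}

Let $\mathfrak Y$ be the interior of the set of $\x$ in the unit polydisc for which $\sum_{\alpha\in\Phi_+}\mult(\alpha)|\x^\alpha|$ converges. It is independent of $q$ and contains the region $\sum|x_i|<1$. In affine type it is the whole polydisc.

\begin{Thm}\label{thm-axiom}
Let $Z_I$ be the quadratic axiomatic multiple Dirichlet series of a simply-laced Kac-Moody root system. Then $\Dre Z_I$ is holomorphic on $\mathfrak Y$.
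\end{Thm}

\begin{proof}
The rank of Lusztig's form can only drop when $v$ is specialized. So, by \cite[33.1.3]{Lu}, the Hilbert series of $B$, and hence that of $\fa$, is dominated by $\prod(1-\x^\alpha)^{-\mult(\alpha)}$. Apply Lemma \ref{lem-unif} with $J=I$.
\end{proof}

\begin{Thm}\label{thm-main}
Let $Z$ be the series \eqref{eqn-Z} of an $M$-admissible coefficient system for a simply-laced Kac-Moody root system. Then $\Dre Z$ is holomorphic for $|x_i|<1/(16M)$. Thus $Z$ continues meromorphically to the region
\[ \mathfrak{Re}(s_i)>\tfrac12+\log_q(16M)\qquad(i=1,\dots,r), \]
and its only singularities there are at most simple poles along $q\,\x^{2\alpha}=1$ for $\alpha\in\Pre$.
\end{Thm}

\begin{proof}
We show that, to any given order, $Z$ is a specialization of a series $Z_J$. Suppose that each $j\in J$ is given a degree $\phi(j)\in Q_+\setminus\{0\}$ and a number $\omega_j$. We require that $\phi(i)=\alpha_i$ and $\omega_i=1$ for $i\in I$, that $|\omega_j|\le q^{-1/2}$ for $j\notin I$, and that $j,k$ are adjacent exactly when $(\phi(j),\phi(k))$ is odd. Then $\phi:Q^J\to Q$ preserves the bilinear forms modulo $2$. So the substitution $x_j=\omega_j\x^{\phi(j)}$ turns $Z_J$ into the series \eqref{eqn-Z} of the coefficient system
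\[ p'_e(\beta)=\sum_{\phi(\gamma)=\beta}p^J_e(\gamma)\prod_j\omega_j^{ek_j},\qquad\gamma=\sum k_j\alpha_j, \]
where $p^J$ is the system of Theorem \ref{thm-sawin}.

We construct $I=J_1\subseteq J_2\subseteq\cdots$ such that $d(\phi(j))\le m$ on $J_m$, and such that the system $p'$ of $J_m$ agrees with $p$ up to height $m$. Let $m\ge2$ and $d(\beta)=m$, and let $p'$ be the system of $J_{m-1}$. Only $\gamma$ of height at least two contribute to $p'_e(\beta)$. So $p_e(\beta)-p'_e(\beta)$ is a sum of functions $\pm\omega^e$ with $|\omega|\le q^{-1}$. For each of them adjoin a vertex $j$ with $\phi(j)=\beta$. Take $(\epsilon_j,\omega_j)=(0,q^{1/2}\omega)$ for the plus sign, and $(\epsilon_j,\omega_j)=(1,-q^{1/2}\omega)$ for the minus sign. This adds $\pm\omega^e$ to $p'_e(\beta)$ and changes nothing else up to height $m$. Doing so for all $\beta$ of height $m$ defines $J_m$.

Put $\varrho=1/(16M)$ and $\nu_m=\sum_{j\in J_m}\varrho^{d(\phi(j))}$. By \eqref{eqn-cobar}, the dimension of $\rH^*_c(\mathcal B_\gamma)$ is at most the rank of $\Omega(\Sh)_\gamma$. For $d(\gamma)=n$ this rank is the coefficient of $\x^\gamma$ in $2^{n-1}(\sum_jx_j)^n$. Hence
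\[ \nu_m\le\sum_{n\ge1}(M\varrho)^n+\sum_{n\ge2}2^{n-1}\nu_{m-1}^n . \]
We have $\nu_1\le1/16$. If $\nu_{m-1}\le1/8$, then $\nu_m\le1/15+1/24<1/8$. So $\nu_m\le1/8$ for all $m$.

Set $x_i=\varrho$ for $i\in I$, and $x_j=q^{-1/2}\varrho^{d(\phi(j))}$ for the other $j\in J_m$. Since $\dim\fa_\gamma$ is at most the number of words of degree $\gamma$, the first sum in \eqref{eqn-hyp} converges, and the second expression is at most $\nu_m/(1-\nu_m)^2<1/2$. By Lemma \ref{lem-unif}, the sum of the absolute values of the terms of $\Dre Z$ of degree at most $m$, at the point $(\eta\varrho,\dots,\eta\varrho)$, is bounded independently of $m$. Let $m\to\infty$.
\end{proof}

We recall the untwisted coefficients of Lee and Zhang \cite[\S\S2--3]{LZ} for quadratic characters, writing $x_i$ for their $qx_i$. Let $\tau$ be a variable. The Chinta-Gunnells action is given by
\[ \x^\beta|\sigma_i=\x^\beta\,\frac{(1-\tau^2)\,x_i^{2\lfloor\mu/2\rfloor}+\gamma(\mu)\,(x_i^{\mu}-x_i^{\mu-2})}{1-\tau^2x_i^2},\qquad\mu=1-(\beta,\alpha_i), \]
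where $\gamma(\mu)=\tau$ for odd $\mu$ and $\gamma(\mu)=-1$ for even $\mu$. Let $\Phi(w)$ be the set of positive roots that $w$ makes negative. Put $j(w)=\prod_{\alpha\in\Phi(w)}(-\x^{2\alpha})$ and
\[ s=\sum_{w\in W}j(w)\,(1|w),\qquad D_\tau=\prod_{\alpha\in\Phi_+}(1-\tau^2\x^{2\alpha})^{\mult(\alpha)},\qquad N=\frac{sD_\tau}{D_1}. \]
With the quadratic Gauss sums normalized to be positive, $p_e(\beta)$ is the coefficient of $\x^\beta$ in $N$ at $\tau=q^{-e/2}$.

\begin{Prop}\label{prop-LZ}
The coefficient system of Lee and Zhang is $8r$-admissible. Hence Theorem \ref{thm-main} applies to their series over $\F_q(T)$.
\end{Prop}

\begin{proof}
Suppose that $\sigma_iw$ is longer than $w$, and put $z=\x^{w^{-1}\alpha_i}$. As in \cite[\S2]{LZ}, the series $\x^{-(\sigma_iw)^{-1}\beta}j(\sigma_iw)(\x^\beta|\sigma_iw)$ is a combination of two series of the same kind for $w$, with coefficients
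\[ -\frac{(1-\tau^2)z^a}{1-\tau^2z^2}\quad(a=2\text{ or }3)\qquad\text{and}\qquad\frac{\gamma(\mu)(z-z^3)}{1-\tau^2z^2}. \]
So $j(w)(1|w)$ is a power series over $\Z[\tau]$ in the $\x^\alpha$, $\alpha\in\Phi(w)$, with no constant term if $w\ne1$. Replace all integer coefficients by their absolute values, and put $\tau=1$ and $x_i=1/(4r)$. Then the two coefficients above have sum at most $2z\le1/(2r)$. There are at most $r^n$ elements of length $n$, so $s$ is majorized by $2$. Also $D_\tau/D_1$ is majorized by $(1-\sum x_i^2)^{-2}\le2$. Thus the integer coefficients of $N$ in height $m\ge2$ have total absolute value at most $4(4r)^m\le(8r)^m$. In rank one, $N=1+\tau x_i$. It remains to prove that $N\equiv g\pmod{\tau^2}$, where $g=1+\tau\sum x_i$. Equivalently, we need $s\equiv D_1g$.

The formula for the action gives $g|\sigma_i\equiv g\pmod{\tau^2}$. So both $s$ and $D_1g$ satisfy $f\equiv-x_i^2\,(f|\sigma_i)$. Suppose that they differ modulo $\tau^2$. Among the terms of their difference with the least power of $\tau$, take one of least height, say in degree $\beta$; clearly $\beta\ne0$. At $\tau=0$ we have $x_i^2(\x^\beta|\sigma_i)=\x^\beta x_i^{2\lceil\mu/2\rceil}$. So minimality forces $\mu>0$, that is, $(\beta,\alpha_i)\le0$ for every $i$.

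Such a $\beta$ satisfies $w\beta\in Q_+$ for all $w$. It is therefore not a sum of elements of any $\Phi(w)$, and does not occur in $s$. By the denominator formula, a nonzero exponent of $D_1$ has inner product at least $4$ with some simple root. So every nonzero exponent of $D_1g$ has positive inner product with some simple root, and $\beta$ does not occur in $D_1g$ either. This is a contradiction.
\end{proof}

Now let $\Gamma$ be the star with leaves $1,\dots,k$ and center $r=k+1$. The \emph{level} of a root is its coefficient of $\alpha_r$. Consider
\[ Z(\x)=\sum_{f\text{ monic, square-free}}\frac{L(s_1,\chi_f)\cdots L(s_k,\chi_f)}{|f|^{s_r}},\qquad\chi_f=\Big(\frac f\cdot\Big). \]

\begin{Thm}\label{thm-moments}
Let $k\ge1$ and $q\equiv1\pmod4$, and fix $s_1,\dots,s_k$ with real part $1/2$.

(1) The function $\Dre Z$ is holomorphic in the disc $|x_r|<(16r)^{-r}$. So every pole $x_r=\xi$ of $Z$ in this disc solves $q\,\x^{2\alpha}=1$ for a positive real root $\alpha$, and its order is at most the number of such roots.

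(2) Let $n_0\ge1$ and $(n_0+1)^{-1}<\Theta<n_0^{-1}$, and assume $q>(16r)^{2r/\Theta}$. Then
\[ \sum_{\substack{f\text{ monic, square-free}\\ \deg f=n}}\ \prod_{i=1}^kL(s_i,\chi_f)=-q^{n/2}\sum_\xi\operatorname*{Res}_{x_r=\xi}\frac{Z(\x)}{x_r^{n+1}}+O_{k,q,\Theta}\big(q^{(1+\Theta)n/2}\big), \]
where $\xi$ runs over the solutions of $q\,\x^{2\alpha}=1$ for the real roots $\alpha$ of levels $1,\dots,n_0$. For generic $s_1,\dots,s_k$ each of these poles is at most simple.
\end{Thm}

\begin{proof}
The series $Z$ has the form \eqref{eqn-Z}, with $p_e(\beta)=q^{-e\,d(\beta)/2}$ if $\beta=\alpha_r$ or $\beta$ does not involve $\alpha_r$, and $p_e(\beta)=0$ otherwise. This system is $r$-admissible. Write $\Dre Z=\sum_nc_n(x_1,\dots,x_k)\,x_r^n$, and let $\varrho<1/(16r)$. By Theorem \ref{thm-main}, $c_n=O(\varrho^{-n})$ when all $|x_i|\le\varrho$.

For $\deg f=n$, the product $(1-qx_i^2)L(s_i,\chi_f)$ is a polynomial in $x_i$ of degree at most $n+1$. In a root of positive level, the coefficient of a leaf $\alpha_i$ is at most the level, as one sees by applying $\sigma_i$. Hence $c_n$ is a polynomial of degree at most $n+1$ in each variable. By the maximum principle, applied to the reversed polynomial in each variable, $c_n=O(\varrho^{-n-kn})=O(\varrho^{-rn})$ when all $|x_i|=1$. The factors of $\Dre$ of level zero do not vanish there, and (1) follows.

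A root of level $l$ gives points with $|\xi|=q^{-1/(2l)}$. So (2) is the residue theorem on the circle $|x_r|=q^{-\Theta/2}$. Distinct positive real roots are not proportional, so they give distinct points for generic $s_i$.
\end{proof}

At $s_1=\dots=s_k=1/2$, the sum of residues in (2) has the form $\sum_{l\le n_0}Q_l(n)\,q^{(1/2+1/(2l))n}$, where $Q_l$ is a polynomial on each residue class modulo $2l$. This is the expansion in \cite[Conjecture 1.2]{DT}.

\begin{Exa}
For the fifth moment the root system is hyperbolic. It has $32$ roots of level one, all real. At level two it has $40$ real roots, ten isotropic roots of multiplicity $4$, and the root $\alpha_1+\dots+\alpha_5+2\alpha_6$ of norm $-2$ and multiplicity $11$. The denominator taken over all positive roots would allow each of these $51$ roots to contribute terms of size $q^{3n/4}$ to the shifted moment. Theorem \ref{thm-moments} shows that, for large $q$, the eleven imaginary roots contribute nothing.
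\end{Exa}

\begin{Rmk}
Diaconu and Twiss compute the residues at real roots from the functional equations, assuming their conjectures. We have proved that there are no other poles in our region, but we have not rederived their formulas for the residues.

The restriction to a smaller region than the Tits cone arises because we bound a trace by a dimension, and in indefinite type the dimensions can grow exponentially. Reaching the whole cone for fixed $q$ appears to require cancellation among Frobenius eigenvalues. The restriction to quadratic characters enters through Proposition \ref{prop-key}, and we do not know whether its analogue holds in odd characteristic.
\end{Rmk}

\end{document}
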